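\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\CC}{\mathbb{C}} \newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}} \newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}} \newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}} \newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}} \newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\Pic}{\operatorname{Pic}} \newcommand{\vol}{\operatorname{vol}}
\newcommand{\SO}{\operatorname{SO}} \newcommand{\Orth}{\operatorname{O}}
\newcommand{\Ad}{\operatorname{Ad}} \newcommand{\av}{\operatorname{av}}
\newcommand{\Eff}{\overline{\operatorname{Eff}}}
\newcommand{\ve}{\varepsilon}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}

\title{Extremal and big Heegner divisors}
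\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to an absolute constant factor, the discriminant at which
Noether-Lefschetz divisors stop being extremal in the pseudo-effective cone
of the moduli space of K3 surfaces of degree $2d$. The main step is a bigness
theorem for Heegner divisors that is uniform over all orthogonal Shimura
varieties of a given dimension $n\geq 4$. Its proof counts the points where
$n$ branches of the divisor meet.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

A prime divisor can occupy two opposite positions in the pseudo-effective
cone $\Eff(X)$ of a variety $X$. It may span an extremal ray, as the
exceptional divisors of birational contractions do, or it may be big, that is,
lie in the interior. Moduli spaces often come with an infinite series of
natural divisors, and one would like to know where these lie. On
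$\overline{M}_{1,n}$ with $n\geq3$ there is such a series consisting of
extremal divisors (\cite{CC}). A compact Hermitian locally symmetric space, in
contrast, has only finitely many exceptional totally geodesic divisors
(\cite{MT} for surfaces, \cite{KM} in general).

We study this question for the moduli space $\cF_{2d}$ of quasi-polarized K3
surfaces of degree $2d$. Its irreducible Noether-Lefschetz divisors
$P_{\Delta,\delta}$ are indexed by a rational number $\Delta>0$ and a class
$\pm\delta\in\ZZ/2d$, see Section~\ref{sec:K3}. The Picard lattice of a very
general member of $P_{\Delta,\delta}$ has determinant $-4d\Delta$. These
divisors span $\Pic_\QQ(\cF_{2d})$ by \cite{BLMM}, and the dimension of this
space grows linearly in $d$ by \cite{Br}.

The study of $\Eff(\cF_{2d})$ was begun by Peterson \cite{Pe}. Bruinier and
M\"oller \cite{BM} proved that for fixed $d$ the rays of the
$P_{\Delta,\delta}$ converge to the ray of the Hodge class~$\lambda$. Hence all
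but finitely many of these divisors are big. This was made effective in
\cite{BBFW}, with a bound that involves the coefficients of an auxiliary
modular form depending on $d$. In the other direction, Barros, Flapan and
Zuffetti \cite{BFZ} gave a numerical criterion for extremality. They deduced,
for example, that $P_{\Delta,\delta}$ is extremal if
$4\Delta^2\operatorname{ord}(\delta)<1$, and also if $\Delta$ and
$\operatorname{ord}(\delta)$ are fixed and $d$ is large. These results leave
open where extremality ends. We locate the transition up to a constant factor.

\begin{Thm}\label{thm:K3}
There is an absolute constant $C$ such that the following holds for all $d$.
\begin{enumerate}
\item[i)] If $\Delta\leq\frac12\,d^{1/19}$, then $P_{\Delta,\delta}$ spans an
extremal ray of $\Eff(\cF_{2d})$.
\item[ii)] If $\Delta\geq C\,d^{1/19}$, then $P_{\Delta,\delta}$ is big.
\end{enumerate}
In particular, the number of extremal rays of $\Eff(\cF_{2d})$ spanned by
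Noether-Lefschetz divisors has exact order $d^{20/19}$ as $d\to\infty$.
\end{Thm}

For large $d$ there are thus many more extremal rays than the dimension of the
cone. Few of them can lie on a common face.

\begin{Thm}\label{thm:faces}
The largest number of irreducible Noether-Lefschetz divisors contained in a
proper face of $\Eff(\cF_{2d})$ has exact order $d^{20/21}$ as $d\to\infty$.
\end{Thm}

Both upper bounds come from a statement about an arbitrary orthogonal Shimura
variety of dimension $n\geq4$. Let $H$ be a sum of distinct irreducible Heegner
divisors and let $e=H\cdot\lambda^{n-1}/\lambda^n$. We prove in
Theorem~\ref{thm:main} that the classes
\[
H-(1-\ve)\,e\lambda\qquad\text{and}\qquad(1+\ve)\,e\lambda-H
\]
are big as soon as $e\geq C(n,\ve)$. The constant depends neither on the
lattice nor on the group. In this sense the convergence to the Hodge ray found
in \cite{BM} is uniform. Our constants $C$ come from a compactness argument and
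are not explicit.

Section~\ref{sec:criterion} reduces this statement to counting the points where
$n$ branches of $H$ cross. We count them in Section~\ref{sec:count}, using
unipotent flows and the Szemer\'edi-Trotter theorem. The lower bounds in
Theorems~\ref{thm:K3} and~\ref{thm:faces} are obtained in Section~\ref{sec:K3}
by estimating the intersection numbers that appear in the criterion
of~\cite{BFZ}.

\section{Orthogonal Shimura varieties and arrangements}\label{sec:background}

We fix notation and collect the standard facts used later.

\medskip
\paragraph{\bf The period domain}
Let $L$ be an even lattice of signature $(n,2)$ with $n\geq4$, and put
$Q(x)=\frac12(x,x)$. We identify $V=L\otimes\RR$ with a fixed quadratic space.
Then neither $G=\SO(V)^0$ nor the domain $\cD$, a component of
\[
\{z\in V_\CC : Q(z)=0,\ (z,\bar z)<0\}/\CC^\times,
\]
depends on $L$. Let $\Gamma$ be a subgroup of finite index in the group
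$\Orth^+(L)$ of isometries preserving $\cD$, and put $X=\Gamma\backslash\cD$.
This variety has quotient singularities. Its Baily-Borel compactification
$\overline X$ is normal and projective, with boundary of dimension at most one.

The Hodge class $\lambda$ is ample on $\overline X$, and the sections of
$k\lambda$ are the modular forms of weight $k$. Its Chern form $\omega$ is an
invariant K\"ahler form on $\cD$. By \cite{Mu} the $\lambda$-degree of a
subvariety of $X$ is the integral of the appropriate power of $\omega$. The
{\em relative degree} of a divisor $D$ is
\[
e(D)=\frac{D\cdot\lambda^{n-1}}{\lambda^n}.
\]
It does not change under pullback to a subgroup of finite index.

\medskip
\paragraph{\bf The pseudo-effective cone}
The group $G$ has property (T), so its lattices have first Betti number zero.
Therefore $\Pic_\RR(X)$ is finite-dimensional and embeds into $H^2(X,\RR)$. We
write $\Eff(X)\subset\Pic_\RR(X)$ for the closure of the cone of effective
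divisors, and we call its interior points {\em big}. The class $\lambda$ is
big, since every prime divisor is contained in the divisor of a modular form.

\begin{Lemma}\label{le:salient}
If $\beta\in\Eff(X)$ and $e(\beta)=0$, then $\beta=0$.
\end{Lemma}

\begin{proof}
We may assume that $\Gamma$ is torsion-free. Write $\beta$ as the limit of a
sequence of effective divisors. The intersection $\Sigma$ of $n-2$ very general
hyperplane sections of $\overline X$ is a smooth projective surface in $X$ that
is contained in none of them. Thus $\beta|_\Sigma$ is pseudo-effective of
degree zero, and so it vanishes in $H^2(\Sigma,\RR)$. The map
$H^2(X,\RR)\to H^2(\Sigma,\RR)$ is injective by the Lefschetz theorem for
general linear sections of smooth quasi-projective varieties
(\cite[Part II]{GM}).
\end{proof}

\paragraph{\bf Arrangements}
Let $\cY\subset\PP(V)$ be the set of positive lines. It is homogeneous under
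$G$. Each $v\in\cY$ defines a hyperplane $\cD_v=\{z\in\cD:(v,z)=0\}$. An
{\em arrangement} $\cA\subset\cY$ is a finite union of $\Gamma$-orbits of
rational lines. Its {\em divisor} is the $\QQ$-divisor $H$ on $X$ whose
pullback to $\cD$ is $\sum_{v\in\cA}\cD_v$.

We call $\Gamma$ {\em adapted} to $\cA$ if it is a torsion-free subgroup of $G$
and distinct hyperplanes in the same $\Gamma$-orbit in $\cA$ are disjoint. This
can always be achieved by intersecting $\Gamma$ with $G$ and with a principal
congruence subgroup of large level $q$. Indeed, if $v\in L$ and $\gamma v$
define distinct hyperplanes that meet, then $0<Q(\gamma v-v)<4Q(v)$, whereas
$q^2$ divides $Q(\gamma v-v)$.

A {\em corner} is an ordered $n$-tuple of linearly independent elements of
$\cY$ whose hyperplanes have a common point $z\in\cD$. In this case the tuple
spans $z^\perp\cap V$. The point $z$ is unique, and the $n$ hyperplanes meet
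transversally at $z$. We call $z$ the {\em vertex} of the corner. For adapted
$\Gamma$ we let $N_K(\cA)$ be the number of $\Gamma$-orbits of corners in
$\cA^n$ whose vertex lies on at most $K$ hyperplanes of $\cA$. This number is
finite, because a vertex gives an isolated point of the intersection of $n$
components of $H$.

\medskip
\paragraph{\bf Integral geometry}
Let $\sigma$ be the $G$-invariant measure on $\cY$. The current
$\int_\cY[\cD_v]\,d\sigma(v)$ is invariant and hence a multiple of $\omega$. We
scale $\sigma$ so that it equals~$\omega$. Applying this identity $n$ times
gives Crofton's formula
\begin{equation}\label{eq:crofton}
\sigma^n\bigl(\{\text{corners with vertex in }B\}\bigr)
=\int_B\omega^n=:\vol(B)
\end{equation}
for open sets $B\subset\cD$. If $\Gamma$ is adapted and $dg$ is the invariant
probability measure on $\Gamma\backslash G$, then
\begin{equation}\label{eq:mean}
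\int_{\Gamma\backslash G}\,\sum_{v\in\cA}\varphi(g^{-1}v)\,dg
=e(H)\int_\cY\varphi\,d\sigma\qquad\text{for }\varphi\in C_c(\cY).
\end{equation}
In fact, the left hand side defines an invariant measure on $\cY$. The constant
is found by taking $\varphi(v)=\int_{\cD_v}\chi\,\omega^{n-1}$ with
$\chi\in C_c(\cD)$.

\section{A criterion for bigness}\label{sec:criterion}

If the hyperplanes of $\cA$ were placed independently, then by
\eqref{eq:crofton} and \eqref{eq:mean} we would expect $e(H)^n\lambda^n$
corners on $X$. The purpose of this section is to show that such a count
determines the position of $H$ in the pseudo-effective cone. Throughout the
section $\Gamma$ is adapted to $\cA$ and $e=e(H)$.

\begin{Prop}\label{prop:criterion}
For every $\ve>0$ there is $\eta=\eta(n,\ve)>0$, and for every $K$ there is
$C=C(n,\ve,K)$, with the following property. If $e\geq C$ and
$N_K(\cA)\geq(1-\eta)e^n\lambda^n$, then $H-(1-\ve)e\lambda$ and
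$(1+\ve)e\lambda-H$ are big.
\end{Prop}

The divisor $H$ need not be nef. The next lemma replaces it by a nef class on a
birational model, at the cost of a bounded multiple of $\lambda$. The series
$F_j$ in the proof are of the kind used by Looijenga \cite{Lo} to compactify
arrangement complements.

\begin{Lemma}\label{le:nef}
For all positive integers $K$ and $t$ there are an integer $t'\leq t$, a
resolution $\pi\colon Y\to\overline X$ with $Y$ projective, and a nef
$\QQ$-divisor $A$ on $Y$ such that
\[
\pi_*A\sim_\QQ H+t'\lambda\qquad\text{and}\qquad
A^n\geq(1-K^2/t)\,N_K(\cA).
\]
\end{Lemma}

\begin{proof}
Give each $\Gamma$-orbit in $\cA$ one of $t$ colors, independently and
uniformly at random. Call a corner {\em good} if it is counted by $N_K(\cA)$
and all hyperplanes of $\cA$ through its vertex have different colors. These
hyperplanes belong to different orbits, so each of the counted corners is good
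with probability at least $1-K^2/t$. Fix a coloring with at least
$(1-K^2/t)N_K(\cA)$ orbits of good corners. Let $\cA_1,\dots,\cA_{t'}$ be the
non-empty color classes and $H_1,\dots,H_{t'}$ their divisors.

Choose an even $k>n+2$ such that $k\lambda$ is very ample. Represent each line
in $\cA$ by a vector with $Q(v)=1$ and put
\[
F_j(z)=\sum_{v\in\cA_j}(v,z)^{-k}.
\]
These vectors lie in finitely many lattices in $V$, and
$\|v\|^2\ll1+|(v,z)|^2$ locally uniformly in $z$. So the series converges to a
meromorphic modular form of weight $k$ with polar divisor $kH_j$. Let $F_0$ be
a general holomorphic modular form of weight $k$. It vanishes at no vertex of a
good corner, and its divisor shares no component with the divisor of any $F_j$.
The function $f_j=F_j/F_0$ is meromorphic on $X$. It is rational on
$\overline X$, since the boundary has codimension at least two.

Take $Y$ such that all $f_j$ become morphisms $Y\to\PP^1$. The divisors
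$A_j=\frac1kf_j^*(\infty)$ are nef, and $\pi_*A_j\sim_\QQ H_j+\lambda$. Put
$A=\sum_jA_j$.

Let $j_1,\dots,j_n$ be distinct. Then $k^nA_{j_1}\cdots A_{j_n}$ is the degree
of the map
\[
(f_{j_1},\dots,f_{j_n})\colon Y\to(\PP^1)^n.
\]
Consider a good corner with colors $(j_1,\dots,j_n)$. Near its vertex, local
equations $x_1,\dots,x_n$ of its hyperplanes are coordinates on $X$, and
$1/f_{j_i}$ is a unit times $x_i^k$. Thus a general point close to
$(\infty,\dots,\infty)$ has $k^n$ preimages near this vertex. A good corner is
determined by its vertex and its colors. Hence $A_{j_1}\cdots A_{j_n}$ is at
least the number of orbits of good corners with these colors. Summing over
$(j_1,\dots,j_n)$ gives the bound for $A^n$.
\end{proof}

We need two inequalities for nef and big classes $\alpha,\beta$ on a projective
manifold of dimension $n$. By Khovanskii and Teissier the sequence
$\alpha^j\cdot\beta^{n-j}$ is log-concave (\cite[Section~1.6]{La}). If $s$ is
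the largest number for which $\alpha-s\beta$ is pseudo-effective, then the
Diskant inequality \cite[Theorem~F]{BFJ} states that
\begin{equation}\label{eq:diskant}
\Bigl((\alpha^{n-1}\!\cdot\beta)^{\frac1{n-1}}
-s\,(\beta^n)^{\frac1{n-1}}\Bigr)^n
\leq(\alpha^{n-1}\!\cdot\beta)^{\frac n{n-1}}
-(\alpha^n)\,(\beta^n)^{\frac1{n-1}}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Let $\eta$ be small and choose an integer $t\geq K^2/\eta$. Choose $C$ such
that $e\geq C$ implies $t\leq\eta e$ and $e^n\geq(1-\eta)(e+t)^n$. With $A$ as
in Lemma~\ref{le:nef} put
\[
\alpha=\frac A{e+t'},\qquad\beta=\pi^*\lambda,\qquad
a_j=\frac{\alpha^j\cdot\beta^{n-j}}{\lambda^n}.
\]
Then $a_0=a_1=1$ and $a_n\geq(1-\eta)^3$. In particular $\alpha$ is big. By
log-concavity all $a_j$ lie in $[1-3\eta,1]$.

Both sides of \eqref{eq:diskant} are homogeneous of the same degree in the
intersection numbers, so we may replace these by the $a_j$. The right hand side
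is then at most $6\eta$. The same holds with $\alpha$ and $\beta$ interchanged.
It follows that $\alpha-s\beta$ and $\beta-s\alpha$ are big for every rational
$s$ with
\[
0<s<1-3\eta-(6\eta)^{1/n}.
\]
Pushing forward to $X$ we see that $H-(s-\eta)e\lambda$ and
$s^{-1}(1+\eta)e\lambda-H$ lie in $\Eff(X)$. If $\eta$ is small enough in terms
of $n$ and $\ve$, we can take $s$ with $s-\eta>1-\ve$ and
$s^{-1}(1+\eta)<1+\ve$. Since $\lambda$ is big, the proposition follows.
\end{proof}

\section{Counting corners}\label{sec:count}

We now show that the hypothesis of Proposition~\ref{prop:criterion} holds for
every arrangement of large relative degree.

\begin{Prop}\label{prop:count}
For every $\eta>0$ there are $K$ and $C$, depending only on $n$ and $\eta$,
such that $N_K(\cA)\geq(1-\eta)e(H)^n\lambda^n$ whenever $\Gamma$ is adapted to
$\cA$ and $e(H)\geq C$.
\end{Prop}

There are two steps. First, the hyperplanes are equidistributed near most
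points of $X$. Second, most corners in an equidistributed set have few further
hyperplanes through their vertex.

\medskip
\paragraph{\bf Equidistribution with varying lattice}
The following statement strengthens the mean value formula \eqref{eq:mean}.

\begin{Prop}\label{prop:equi}
Let $L_i$ be lattices of signature $(n,2)$, with arrangements $\cA_i$ and
adapted groups $\Gamma_i$. Suppose that the relative degrees $e_i$ tend to
infinity. Then for every $\varphi\in C_c(\cY)$
\[
\int_{\Gamma_i\backslash G}\Bigl|\frac1{e_i}\sum_{v\in\cA_i}\varphi(g^{-1}v)
-\int_\cY\varphi\,d\sigma\Bigr|\,dg\longrightarrow0.
\]
\end{Prop}

The method is that of Ratner \cite{Ra} and of \cite{EMV}, \cite{EMMV}.
Polynomial divergence of nearby orbits gives additional invariance, and a
spectral gap turns this into equidistribution. As in \cite{7s}, we compare
different lattices by mapping their quotients to a single compact $G$-space.

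Fix $v_0\in\cY$. Let $G_0$ be its stabilizer and $S\cong\SO(n-1,2)^0$ the
identity component of $G_0$. Since $n\geq4$, the group $S$ is almost simple and
has property (T). We have
$\operatorname{Lie}(G)=\operatorname{Lie}(S)\oplus\fr$, where $\fr$ is the
standard representation of $S$. Fix a norm on $\fr$ and Haar measures on $G$
and $S$. A {\em periodic set} $O\subset\Gamma\backslash G$ is a finite union of
closed $S$-orbits of finite volume. We write $\mu_O$ for its volume measure
scaled to total mass one, and we put $w(O)=\vol(O)/\vol(\Gamma\backslash G)$.

\begin{Lemma}\label{le:pairs}
For every $\kappa>0$ there is $w_0$, independent of $\Gamma$, with the
following property. If $w(O)\geq w_0$ and $E\subset O$ satisfies
$\mu_O(E)\geq0.99$, then there are $x,x'\in E$ with $x'=x\exp(r)$ for some
$r\in\fr$ with $0<|r|<\kappa$.
\end{Lemma}

\begin{proof}
Fix a ball $\cU$ around $1$ in $S$. Let $E'$ be the set of $y\in O$ such that
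$yh\in E$ for at least three quarters of all $h\in\cU$. By Markov's inequality
$\mu_O(E')\geq1/2$.

Let $\fr'$ be a small ball around $0$ in $\fr$. The map
$O\times\fr'\to\Gamma\backslash G$ given by $(y,r)\mapsto y\exp(r)$ is a local
diffeomorphism, and its Jacobian is bounded below independently of $\Gamma$
and $O$. So it is not injective on $E'\times\fr'$ if $w(O)$ is large in terms
of $\fr'$. We obtain $y,y'\in E'$ with $y'=yg$, where $g=\exp(r_1)\exp(-r_2)$
for distinct $r_1,r_2\in\fr'$. Note that $g\notin S$.

For $h\in\cU$ write $gh=\theta(h)\exp(r(h))$ with $\theta(h)\in S$ and with
$r(h)\in\fr$ small. Then $r(h)\neq0$. As $\fr'$ shrinks, $r(h)$ tends to zero
uniformly and $\theta$ tends to the inclusion in the $C^1$-topology. For small
$\fr'$ we therefore have $|r(h)|<\kappa$ on $\cU$, and $y\theta(h)\in E$ for
more than half of all $h\in\cU$. One of these $h$ also satisfies $y'h\in E$.
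Take $x=y\theta(h)$ and $x'=y'h$.
\end{proof}

\begin{Lemma}\label{le:invariance}
Let $\Omega$ be a compact metrizable space with a continuous right action
of~$G$. Let $\Phi_i\colon\Gamma_i\backslash G\to\Omega$ be continuous
equivariant maps, and let $O_i\subset\Gamma_i\backslash G$ be periodic sets
with $w(O_i)\to\infty$. If the measures $\nu_i=\Phi_{i*}\mu_{O_i}$ converge
weakly to $\nu$, then $\nu$ is $G$-invariant.
\end{Lemma}

\begin{proof}
The measure $\nu$ is $S$-invariant. {\em Assume first that it is $S$-ergodic.}
Choose finitely many unipotent one-parameter subgroups that generate $S$. By
Moore's ergodicity theorem $\nu$ is ergodic under each of them. For such a
subgroup $(u_t)$ and for $f\in C(\Omega)$ put
\[
\av_Tf(y)=\frac1T\int_0^Tf(yu_t)\,dt.
\]
By the mean ergodic theorem, the continuous function $|\av_{T_0}f-\nu(f)|$ has
arbitrarily small $\nu$-integral for suitable $T_0$. Its $\nu_i$-integral is
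then also small for large $i$. We apply the maximal ergodic inequality for
$\nu_i$ to this function, and we use that
$|\av_T\av_{T_0}f-\av_Tf|\leq2\|f\|_\infty T_0/T$.

For a dense sequence $f_1,f_2,\dots$ in $C(\Omega)$ this gives the following.
For every $j$ there is $T_j$ such that, for all large $i$, the set
$E_{i,j}$ of points $x\in O_i$ with
\begin{equation}\label{eq:generic}
|\av_Tf_l(\Phi_i(x))-\nu(f_l)|\leq1/j
\qquad\text{for all }T\geq T_j\text{ and }l\leq j,
\end{equation}
for each of the chosen subgroups, has measure at least $0.99$.

The number $T_j$ does not depend on $i$. So for suitable $i=i_j$,
Lemma~\ref{le:pairs} gives points $x_j$ and $x_j'=x_j\exp(r_j)$ in $E_{i,j}$
with $r_j\neq0$ as small as we wish. The space $\fr$ has no $S$-fixed vector
other than zero. After passing to a subsequence, one of our subgroups $(u_t)$
therefore moves every $r_j$. Let $\tau_j$ be the first time $t>0$ with
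$|\Ad(u_{-t})r_j|=1$. By taking $r_j$ small we ensure that $\tau_j\geq jT_j$.
The maps
\[
q_j(s)=\Ad(u_{-s\tau_j})\,r_j
\]
are polynomials of bounded degree and have norm at most one on $[0,1]$. Along a
subsequence they converge to a polynomial $q$ with $q(0)=0$ and $|q(1)|=1$.

Let $0<s<s'\leq1$ and $f\in C(\Omega)$. By \eqref{eq:generic} the averages of
$f(\Phi_i(x_j)u_t)$ and of $f(\Phi_i(x'_j)u_t)$ over
$t\in[s\tau_j,s'\tau_j]$ both tend to $\nu(f)$. On the other hand
\[
x_j'u_t=x_ju_t\exp\bigl(q_j(t/\tau_j)\bigr).
\]
Writing $f^s(y)=f(y\exp q(s))$, we conclude that
\[
|\nu(f)-\nu(f^s)|\leq\sup_{s\leq s''\leq s'}\|f^{s''}-f^s\|_\infty.
\]
Letting $s'\to s$ shows that $\exp q(s)$ preserves $\nu$. The stabilizer of
$\nu$ is thus a closed subgroup containing $S$ and containing $\exp(r)$ for
arbitrarily small non-zero $r\in\fr$. Its Lie algebra meets $\fr$
non-trivially. Since $\fr$ is irreducible, the stabilizer is $G$.

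{\em In the general case} choose an orbit $O'\subset O_i$ at random, with
probability proportional to its volume. Let $\Theta_i$ be the law of
$\Phi_{i*}\mu_{O'}$ in the compact space of $S$-invariant probability measures
on $\Omega$. We may assume that $\Theta_i$ converges to a law~$\Theta$. Then
$\nu$ is the barycenter of $\Theta$. Since $S$ has property (T), the ergodic
measures form a closed set (\cite{GW}). So every $\nu'$ in the support of
$\Theta$ is ergodic.

Let $(W_j)$ be a decreasing basis of convex open neighborhoods of such a
$\nu'$. Since $\liminf_i\Theta_i(W_j)>0$, there is $i=i_j$ with
$\Theta_i(W_j)\,w(O_i)\geq j$. Let $O'_j$ be the union of the orbits in $O_i$
whose measure is mapped into $W_j$. Then $w(O'_j)\geq j$, and the images of
$\mu_{O'_j}$ converge to $\nu'$. By the first case $\nu'$ is $G$-invariant.
Hence so is $\nu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:equi}]
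The sets $O_i=\{\Gamma_ig: gv_0\in\cA_i\}$ are periodic by the theorem of Borel
and Harish-Chandra. Unfolding \eqref{eq:mean} shows that $w(O_i)$ is a fixed
multiple of $e_i$. For a probability density $\psi\in C_c(G)$ let
$\rho_{i,\psi}$ be the probability density on $\Gamma_i\backslash G$ defined by
\[
\int_{\Gamma_i\backslash G}f\rho_{i,\psi}\,dg
=\int_{O_i}\int_Gf(xy)\,\psi(y)\,dy\,d\mu_{O_i}(x).
\]
We may assume that $\varphi\geq0$ and $\int\varphi\,d\sigma=1$. Choose $\psi$
such that $\int_{G_0}\psi(hg)\,dh$ is a constant multiple of
$\varphi(g^{-1}v_0)$. By unfolding and \eqref{eq:mean},
\[
\rho_{i,\psi}(\Gamma_ig)=\frac1{e_i}\sum_{v\in\cA_i}\varphi(g^{-1}v).
\]
So we have to show that $\rho_{i,\psi}\to1$ in $L^1$.

We claim that $\|\rho_{i,\psi}-\rho_{i,\psi'}\|_1\to0$ for any two probability
densities $\psi,\psi'\in C_c(G)$. Let $f_i$ be the sign of
$\rho_{i,\psi}-\rho_{i,\psi'}$. Let $\Omega$ be the unit ball of $L^\infty(G)$
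with the weak-$*$ topology and the action $(F\cdot g)(y)=F(gy)$. Define
$\Phi_i(x)(y)=f_i(xy)$. Then
\[
\|\rho_{i,\psi}-\rho_{i,\psi'}\|_1
=\int_\Omega\Bigl(\int_GF\cdot(\psi-\psi')\,dy\Bigr)d\nu_i(F).
\]
By Lemma~\ref{le:invariance} every limit point of $(\nu_i)$ is $G$-invariant.
Its barycenter in $L^\infty(G)$ is therefore constant. Since
$\int(\psi-\psi')=0$, the claim follows.

For $\psi'(y)=\psi(ya)$ the function $\rho_{i,\psi'}$ is the right translate of
$\rho_{i,\psi}$ by $a$. The convergence in the claim is uniform for $a$ in a
compact set, because $\psi\mapsto\rho_{i,\psi}$ does not increase
$L^1$-distances. Since $\|\sqrt\rho-\sqrt{\rho'}\|_2^2\leq\|\rho-\rho'\|_1$,
the unit vectors $\sqrt{\rho_{i,\psi}}\in L^2(\Gamma_i\backslash G)$ are almost
invariant. By property (T) for $G$ their distance from the constants tends to
zero. Thus $\sqrt{\rho_{i,\psi}}\to1$ in $L^2$, and $\rho_{i,\psi}\to1$
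in $L^1$.
\end{proof}

\paragraph{\bf An incidence estimate}
The Szemer\'edi-Trotter theorem \cite{ST} states that for $m$ points in a real
projective space and $l\geq2$, the number of lines containing at least $l$ of
the points is $O(m^2/l^3+m/l)$. We use it to prove a variant of Beck's theorem
on spanned hyperplanes (\cite{Be}).

\begin{Lemma}\label{le:beck}
For $r\geq1$ and $\ve>0$ there are $\beta>0$ and $K$ with the following
property. Let $P$ be a set of $m$ lines in a real vector space such that every
subspace of dimension at most $r$ contains at most $\beta m$ of them. Choose
$v_1,\dots,v_r\in P$ independently and uniformly at random. Then, with
probability at least $1-\ve$, they are linearly independent and their span
contains at most $K$ elements of $P$.
\end{Lemma}

\begin{proof}
The case $r=1$ is trivial. For $r\geq2$ let $\beta_1$ and $K_1$ be constants
for $r-1$ and $\ve/8$, and assume $\beta\leq\beta_1$. The probability of a
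linear dependence is at most $r\beta$, and we discard this event.

Let $W$ be the span of $v_1,\dots,v_{r-2}$. Projection from $W$ maps the
elements of $P$ outside $W$ to a set $P'$ of at most $m$ points in a projective
space. The {\em weight} of a point of $P'$ is the number of its preimages. By
induction, except with probability $\ve/4$, the space $W$ contains at most
$K_1$ elements of $P$ and the images of $v_{r-1}$ and $v_r$ have weight at most
$K_1$. We discard the exceptional event. Let $\ell$ be the line through these
two images. The next two estimates hold for each fixed $W$.

No line contains more than $\beta m$ points of $P'$. Sum the
Szemer\'edi-Trotter bound over dyadic values of $l$ between a parameter
$K_2\geq2$ and $\beta m$. This shows that $O(m^2/K_2+\beta m^2)$ pairs of
points of $P'$ span a line with more than $K_2$ points. So $\ell$ contains more
than $K_2$ points of $P'$ with probability $O(K_1^2/K_2+K_1^2\beta)$. We
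discard this event as well.

Let $K_3\geq K_1$. At most $m/K_3$ points have weight larger than $K_3$. If
$\ell$ passes through such a point, then this point and $v_{r-1}$ determine
$\ell$, and at most $K_1K_2$ possibilities remain for $v_r$. Hence this happens
with probability at most $K_1K_2/K_3$.

In all other cases the span of $v_1,\dots,v_r$ contains at most
$K=K_1+K_2K_3$ elements of $P$. It remains to choose $K_2$ large and $\beta$
small, and then $K_3$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
Write $e=e(H)$ and fix an open ball $B\subset\cD$. Choose a compact set
$\cC\subset\cY$ with $\sigma(\partial\cC)=0$ that contains all $v$ with
$\cD_v\cap B\neq\emptyset$. The corners with vertex in $B$ form an open set
$\cT\subset\cC^n$, and $\sigma^n(\cT)=\vol(B)$ by \eqref{eq:crofton}. Let
$\beta$ and $K$ be given by Lemma~\ref{le:beck} for $r=n$ and
\[
\ve=\frac{\eta\,\vol(B)}{3\,(2\sigma(\cC))^n}.
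\]
Consider the following conditions on a finite measure $\tau$ on $\cC$:
\begin{equation}\label{eq:conditions}
\tau(\cC)<2\sigma(\cC),\qquad
\tau^n(\cT)>(1-\eta/3)\vol(B),\qquad
\sup_\Pi\tau(\Pi)<\beta\,\tau(\cC).
\end{equation}
Here $\Pi$ runs over the hyperplanes of $\PP(V)$. These conditions hold for
$\sigma|_\cC$. They hold in a weak neighborhood of $\sigma|_\cC$ as well,
because $\cT$ is open and the $\Pi$ form a compact family of closed sets.

For $g\in\Gamma\backslash G$ put $P_g=g^{-1}\cA\cap\cC$. Let $\tau_g$ be
$e^{-1}$ times the counting measure of $P_g$. By Proposition~\ref{prop:equi}
there is $C=C(n,\eta)$ such that, for $e\geq C$, the measure $\tau_g$ satisfies
\eqref{eq:conditions} for $g$ in a set of measure at least $1-\eta/3$.

Fix such a $g$. At least $(1-\eta/3)e^n\vol(B)$ elements of $P_g^n$ are corners
with vertex in $B$. The hyperplanes of $g^{-1}\cA$ through the vertex of such a
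corner correspond to the elements of $P_g$ in its span. By
Lemma~\ref{le:beck}, there are more than $K$ of them for at most
$\ve|P_g|^n\leq\frac\eta3e^n\vol(B)$ corners. So at least
$(1-2\eta/3)e^n\vol(B)$ of the corners counted by $N_K(\cA)$ have their vertex
in $gB$.

The mean number of such corners over all $g\in\Gamma\backslash G$ is
$N_K(\cA)\vol(B)/\lambda^n$. Hence
$N_K(\cA)\geq(1-\eta/3)(1-2\eta/3)\,e^n\lambda^n$.
\end{proof}

We can now state the general result.

\begin{Thm}\label{thm:main}
For every $n\geq4$ and $\ve>0$ there is a constant $C(n,\ve)$ with the
following property. Let $L$ be an even lattice of signature $(n,2)$, let
$\Gamma\subset\Orth^+(L)$ have finite index, and let $H$ be the divisor of an
arrangement on $\Gamma\backslash\cD$. If $e(H)\geq C(n,\ve)$, then
\[
H-(1-\ve)\,e(H)\,\lambda\qquad\text{and}\qquad(1+\ve)\,e(H)\,\lambda-H
\]
are big. In particular $H$ is big if $e(H)\geq C(n,1)$.
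\end{Thm}

\begin{proof}
A class is big if its pullback to a finite cover is big. So we may assume that
$\Gamma$ is adapted. Take $\eta$ from Proposition~\ref{prop:criterion} and then
$K$ from Proposition~\ref{prop:count}. The larger of the two resulting
constants $C$ has the required property.
\end{proof}

\section{The case of K3 surfaces}\label{sec:K3}

We have $\cF_{2d}=\Gamma\backslash\cD$ for the lattice
\[
L=\ZZ\ell\oplus U^{\oplus2}\oplus E_8^{\oplus2},\qquad Q(\ell)=d,
\]
of signature $(19,2)$, where $\Gamma$ is the kernel of the action of
$\Orth^+(L)$ on $L^\vee/L\cong\ZZ/2d$. Let $\delta\in L^\vee/L$ and let
$\Delta\in Q(\delta)+\ZZ$ be positive. By Eichler's criterion the primitive
vectors $v\in L^\vee$ with $v\in\delta+L$ and $Q(v)=\Delta$ form exactly one
$\Gamma$-orbit (see \cite[Lemma~4.3]{BM}). We let $P_{\Delta,\delta}$ be the
divisor of the corresponding arrangement. It is a prime divisor or one half of
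a prime divisor. The irreducible Noether-Lefschetz divisors correspond in this
way bijectively to the pairs $(\Delta,\pm\delta)$.

\medskip
\paragraph{\bf Degrees}
Let $M$ be an even lattice of signature $(2k-2,2)$ with $k>2$ that splits off a
hyperbolic plane. Let $\mu\in M^\vee/M$ and let $m\in Q(\mu)+\ZZ$ be positive.
Write $e_M(m,\mu)$ for the relative degree of the divisor $\sum\cD_v$, where
the sum runs over all vectors $v\in\mu+M$ with $Q(v)=m$. By
\cite[Theorem~I]{Ku} this is, up to sign, a Fourier coefficient of an
Eisenstein series of weight $k$. That coefficient is a product of local
densities (\cite{BK}). Expanded as a singular series it reads
\begin{equation}\label{eq:eis}
e_M(m,\mu)=\frac{(2\pi)^km^{k-1}}{\Gamma(k)\sqrt{|M^\vee/M|}}\;
\sum_{c\geq1}\frac1{c^{2k}}\sum_{a\in(\ZZ/c)^\times}\,\sum_{x\in M/cM}
\exp\Bigl(2\pi i\,\frac{a(Q(x+\mu)-m)}c\Bigr).
\end{equation}

\begin{Lemma}\label{le:singular}
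If $k\geq10$ and $M^\vee/M$ is generated by two elements, then the sum over $c$
in \eqref{eq:eis} lies between $0.995$ and $1.005$.
\end{Lemma}

\begin{proof}
The squared absolute value of the sum over $x$ is at most $c^{2k}$ times the
number of $y\in M/cM$ with $(y,M)\subset c\ZZ$. This number is the order of the
$c$-torsion of $M^\vee/M$, so it is at most $c^2$. The term with index $c$ is
therefore bounded by $c^{2-k}\leq c^{-8}$. The term $c=1$ equals one, and
$\zeta(8)<1.005$.
\end{proof}

For $M=L$ the first factor in \eqref{eq:eis} is
$149.98\ldots\cdot m^{19/2}d^{-1/2}$. The vectors divisible by $r\geq2$ in
$L^\vee$ contribute $\sum_{r\mu'=\mu}e_L(m/r^2,\mu')$. This sum has at most $r$
terms, so it is at most $1.005\,r^{-18}$ times that factor. Finally, a
hyperplane is counted twice if $2\delta=0$ and once otherwise. We obtain
\begin{equation}\label{eq:degree}
74\,\Delta^{19/2}d^{-1/2}\leq e(P_{\Delta,\delta})
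\leq151\,\Delta^{19/2}d^{-1/2}.
\end{equation}

\medskip
\paragraph{\bf Intersection numbers}
A general intersection of $17$ hyperplane sections of the Baily-Borel
compactification misses the boundary. Restriction to this surface defines a
symmetric bilinear form
\[
\langle D,D'\rangle=D\cdot D'\cdot\lambda^{17}/\lambda^{19}
\]
on $\Pic_\RR(\cF_{2d})$. It is non-negative on pairs of distinct prime
divisors. For $r=1$ the following lemma is the criterion of \cite{BFZ}, which
is based on \cite[Lemma~4.1]{CC}.

\begin{Lemma}\label{le:face}
Let $P_1,\dots,P_r$ be distinct irreducible Noether-Lefschetz divisors such
that $\sum_j\langle P_i,P_j\rangle<0$ for all $i$. Then they are linearly
independent and span a face of $\Eff(\cF_{2d})$.
\end{Lemma}

\begin{proof}
Suppose that $D=\sum s_jP_j$ satisfies $\langle D,P_i\rangle\geq0$ for all $i$.
Then all $s_j\leq0$. Indeed, if the largest coefficient $s_i$ were positive, we
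would have $\langle D,P_i\rangle\leq s_i\sum_j\langle P_i,P_j\rangle<0$.
Applied to $\pm D$, this gives linear independence.

Every class in $\Eff(\cF_{2d})$ has the form $\gamma+\beta$, where $\gamma$ is
in the cone of the $P_i$ and $\beta$ is in the closed cone generated by the
other prime divisors. This holds because the degree bounds the coefficients of
the $P_i$ in an approximating sequence. Suppose that the sum of two such
classes $\gamma_1+\beta_1$ and $\gamma_2+\beta_2$ lies in the cone of the
$P_i$. Then $\beta_1+\beta_2=\sum s_jP_j$, and all $s_j\leq0$ by the first
paragraph. So $e(\beta_1)=e(\beta_2)=0$, and Lemma~\ref{le:salient} gives
$\beta_1=\beta_2=0$.
\end{proof}

Let $P=P_{\Delta,\delta}$ and $P'=P_{\Delta',\delta'}$, and let $v\in\delta+L$
be a primitive vector of $L^\vee$ with $Q(v)=\Delta$. The lattice
$M=L\cap v^\perp$ has signature $(18,2)$ and period domain~$\cD_v$. Let
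$\iota(P,P')$ be the relative degree, on an arithmetic quotient of $\cD_v$, of
the divisor cut out by the hyperplanes over $P'$ other than $\cD_v$. The linear
form $(v,\cdot)$ is a section of the dual of the Hodge bundle with divisor
$\cD_v$. So the normal bundle of $\cD_v$ has class $-\lambda$, and
\begin{equation}\label{eq:pullback}
\langle P,P\rangle=e(P)\bigl(\iota(P,P)-1\bigr),\qquad
\langle P,P'\rangle=e(P)\,\iota(P,P')\quad\text{for }P'\neq P.
\end{equation}

\begin{Lemma}\label{le:iota}
We have
\[
\iota(P,P')\leq\frac{133}{\sqrt{d\Delta}}
\sum_s\Bigl(\Delta'-\frac{s^2}{4\Delta}\Bigr)^9,
\]
where $s$ runs over the elements of $(\delta,\delta')+\ZZ$ with
$s^2<4\Delta\Delta'$.
\end{Lemma}

\begin{proof}
Since $(v,L)=\ZZ$, we have $|M^\vee/M|=2d\,(v,v)=4d\Delta$. The group
$M^\vee/M$ is a quotient of $L^\vee/M$, which is an extension of $\ZZ/2d$ by
$L/M\cong\ZZ$. So it has two generators. In particular the indefinite lattice
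$M$ of rank $20$ splits off a hyperbolic plane (\cite[Corollary~1.13.5]{Ni}).

Every hyperplane over $P'$ is of the form $\cD_u$ with $u\in\delta'+L$ and
$Q(u)=\Delta'$. The number $s=(u,v)$ lies in $(\delta,\delta')+\ZZ$. For fixed
$s$, the projections $u-\frac s{2\Delta}v$ are distinct, lie in a single coset
$\mu_s\in M^\vee/M$, and have $Q$-value $\Delta'-s^2/4\Delta$. This value is
positive if $\cD_u\neq\cD_v$ meets $\cD_v$. Therefore
\[
\iota(P,P')\leq\sum_se_M\Bigl(\Delta'-\frac{s^2}{4\Delta},\mu_s\Bigr).
\]
The claim follows from \eqref{eq:eis} and Lemma~\ref{le:singular} with $k=10$,
because $(2\pi)^{10}/(2\cdot9!)=132.13\ldots$.
\end{proof}

\paragraph{\bf Extremal rays and faces}
It remains to combine these estimates with Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:K3}]
The sum of a non-negative unimodal function over a coset of $\ZZ$ is at most
its maximum plus its integral. We have $\int_{-1}^1(1-x^2)^9dx<0.5676$. So
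Lemma~\ref{le:iota} gives
\[
\iota(P,P)\leq\bigl(133\,\Delta^{17/2}+151\,\Delta^{19/2}\bigr)\,d^{-1/2}.
\]
For $\Delta\leq\frac12d^{1/19}$ this is at most
$133\cdot2^{-17/2}+151\cdot2^{-19/2}<0.58$. Hence $\langle P,P\rangle<0$ by
\eqref{eq:pullback}, and part i) follows from Lemma~\ref{le:face}. Distinct
divisors with $\langle P,P\rangle<0$ span distinct rays, since their
intersection number is non-negative.

For $\Delta\geq Cd^{1/19}$ we have $e(P)\geq74\,C^{19/2}$ by
\eqref{eq:degree}. So part ii) follows from Theorem~\ref{thm:main}.

There are $d+1$ classes $\pm\delta$. For each of them, the number of admissible
$\Delta\leq x$ lies between $\lfloor x\rfloor$ and $\lceil x\rceil$. As the
Picard rank is at least two, a big class is not extremal. The last assertion
follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:faces}]
For $\delta=a\ell/2d$ and $\delta'=b\ell/2d$ we have
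\[
\bigl(Q(\delta),\,Q(\delta'),\,(\delta,\delta')\bigr)
=\Bigl(\frac{a^2}{4d},\,\frac{b^2}{4d},\,\frac{ab}{2d}\Bigr)\in(\RR/\ZZ)^3.
\]
As $(a,b)$ runs over $(\ZZ/2d)^2$, these points have discrepancy
$O(d^{-1/4})$. To see this, let $0\neq h\in\ZZ^3$ have entries of absolute
value at most $T$. The quadratic form $(h_1a^2+h_2b^2+2h_3ab)/4d$ on
$(\ZZ/2d)^2$ has a radical of order at most $2dT$. So its Gauss sum, divided by
the number of terms, is at most $(T/2d)^{1/2}$ in absolute value. Now apply the
Erd\H{o}s-Tur\'an-Koksma inequality with $T=\lceil d^{1/4}\rceil$.

Put $x=\frac13d^{-1/21}$. By the discrepancy bound there are $O(d^{20/21})$
divisors with $\Delta\leq x$. Each of the other divisors has
$e(P)\gg d^{-20/21}$ by \eqref{eq:degree}. A sum of divisors in a proper face
is not big. By Theorem~\ref{thm:main} their relative degrees therefore add up
to less than $C(19,1)$. This proves the upper bound.

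For the lower bound, let $R$ be the set of $a\in\ZZ/2d$ for which the
fractional part $\Delta_a$ of $a^2/4d$ lies in $[x/2,x]$. Put
$P_a=P_{\Delta_a,a\ell/2d}$. Call $a,b\in R$ {\em neighbors} if $ab/2d$ has
distance less than $2x$ from $\ZZ$, where we allow $a=b$. Since $x^3$ has order
$d^{-1/7}$, the discrepancy bound shows that $|R|\sim dx$ and that there are
$(4+o(1))d^2x^3$ ordered pairs of neighbors. Let $R'$ be the set of elements
with at most $9dx^2$ neighbors. For large $d$ it contains at least half of $R$.

By Lemma~\ref{le:iota} we have $\iota(P_a,P_b)=0$ unless $a$ and $b$ are
neighbors. For neighbors and large $d$ the sum in that lemma has at most one
term, so that $\iota(P_a,P_b)\leq189\,d^{-1/2}x^{17/2}$. Hence for $a\in R'$
\[
\sum_{b\in R'}\iota(P_a,P_b)\leq1701\,d^{1/2}x^{21/2}
=1701\cdot3^{-21/2}<1.
\]
By \eqref{eq:pullback} and Lemma~\ref{le:face}, the distinct divisors among the
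$P_a$ with $a\in R'$ span a face. There are at least $|R'|/2\gg d^{20/21}$ of
them. The face is proper for large $d$, because its dimension is
$O(d^{20/21})$ while the Picard rank grows linearly.
\end{proof}

\end{document}
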